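\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newcommand{\kk}{\Bbbk}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Sym}{\mathfrak{S}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\Tr}{\mathrm{T}}
\newcommand{\Mb}{\mathrm{M}_b}
\newcommand{\sch}{\mathsf{s}}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\ct}{ct}
\DeclareMathOperator{\wt}{wt}

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Example}[Theorem]{Example}
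\theoremstyle{remark}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Claim}[Theorem]{Claim}
\numberwithin{equation}{section}

\title[Highest weights and wall-crossing]{Highest weights and wall-crossing for
Cherednik algebras in every characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the rational Cherednik algebras of the symmetric groups $\Sym_n$ in
characteristic $p$, at a nonzero parameter $c\in\F_p$. With no restriction on $p$
or $n$, we prove that the characters of the simple graded modules span a
polynomial ring under the shuffle product. There is one explicit simple generator
in each degree prime to $p$, and the monomials in the generators are unitriangular
with respect to the simple modules. This labels the simple modules by the
$p$-regular conjugacy classes of $\Sym_n$ and gives each of them a highest weight
for $SL_p$. We then show that the lowest weight of a module is obtained from its
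label by running the two combinatorial wall-crossing algorithms up to the point
$c/p$. Bezrukavnikov's conjecture comparing these algorithms is a corollary. For
$p>n$ we also determine which simple modules have an $\Sym_n$-invariant vector.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $H_n$ be the rational Cherednik algebra of $\Sym_n$ in characteristic $p$,
with parameter $c\in\F_p$. Its simple graded modules are classified by their
lowest weights, which are the simple $\Sym_n$-modules. When $p$ is very large
compared with $n$, the theory is governed by the position of $c/p$ among the
fractions of denominator at most $n$, called walls. Losev showed that crossing a
wall permutes the lowest weights by an extension of the Mullineux involution
\cite{Lo1,Lo2}. Dimakis and Yue \cite{DY} followed the one-row partition through
all the walls. They also recorded a conjecture of Bezrukavnikov, which compares
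this process with a far simpler one that only transposes the parts divisible by
the denominator of the wall. Dobrovolska gave another treatment of the one-row
case and studied the one-column partition of prime size \cite{Do1,Do2}. The
conjecture suggests that the simple modules have a second set of labels, but it
does not say what these labels mean.

Much less is known when $p$ is not large. The localization methods of \cite{BFG}
and the Heisenberg functors of \cite{BL} need large $p$. In fixed characteristic,
the general framework is in \cite{BC}, and explicit results mostly concern small
$n$ or the trivial lowest weight; see for instance \cite{Li,CK,BB}.

In this paper we construct the second set of labels, for all $p$, all $n$ and all
$c\neq0$ in $\F_p$. The character of an $H_n$-module is a sum of words, which
record the eigenvalues of the Dunkl--Opdam operators. For each $m$ prime to $p$ we
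single out the \emph{balanced} words of length $m$, and we let $E_m$ be their sum.
Our main result, Theorem \ref{main}, says that the simple characters for all $n$
span the polynomial ring
$$\Z[E_m : p\nmid m]$$
under the shuffle product, and that each monomial $E_{\mu_1}E_{\mu_2}\cdots$ is
the character of a module with one leading composition factor $L(\mu)$. Every
simple graded module is $L(\mu)$ for exactly one partition $\mu$ with no part
divisible by $p$. It has a highest weight in the weight lattice of $SL_p$, namely
the sum of the fundamental weights with indices $\mu_ic\bmod p$. We do not compute
the multiplicities of the lower composition factors.

Theorem \ref{dictionary} compares the two classifications. To find the lowest
weight of $L(\mu)$, run the simple algorithm backwards from $c/p$ to $0$,
transpose, and run the Mullineux algorithm forwards to $c/p$. This holds for every
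prime, although the algorithms were introduced for $p\gg n$. When $p\le n$ it
gives, for each $c$, a bijection from the $p$-regular classes of $\Sym_n$ to its
irreducible Brauer characters which is defined by representation theory and
computed by wall-crossing. Bezrukavnikov's conjecture follows from the large $p$
case. As another application, Theorem \ref{spherical} shows for every $p>n$ that
$L(\mu)$ has no $\Sym_n$-invariant vector exactly when $c=-j/\mu_i$ in $\F_p$ for
some part $\mu_i$ and some $0<j<\mu_i$.

The shape of the main theorem is modeled on Zelevinsky's classification by
multisegments \cite{Ze}. The modules with characters $E_m$ are degenerate
analogues of the modules on doubly periodic tableaux of Bittmann, Chandler, Mellit
and Novarini \cite{BCMN}, which extend those of \cite{SuV}. Our products are built
with the isomorphism of Bezrukavnikov and Etingof \cite{BE}. The idea of drawing
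weights in characteristic $p$ as points on a circle appears in Webster's work
\cite{We}.

Section \ref{secpre} collects notation and known results. The main theorem is
proved in Section \ref{secmain}. Lowest weights are computed in Section
\ref{secwall} and invariant vectors in Section \ref{secinv}. Appendix \ref{app}
lists the lowest weights for $n=5$ and small primes.

\section{Preliminaries}\label{secpre}

\subsection{Partitions and the Two Algorithms}
Let $\cP_n$ be the set of partitions of $n$, with dominance order
$\trianglelefteq$ and transposition $\lambda\mapsto\lambda^\Tr$. The box in row
$i$ and column $j$ has content $j-i$, and $\ct(\lambda)$ is the sum of the
contents of $\lambda$. We write $\lambda\cup\mu$ for the union of the parts,
$\lambda+\mu$ for the row-wise sum, $b\lambda$ for $\lambda$ with its parts
multiplied by $b$, and $b\star\lambda$ for $\lambda$ with its parts repeated $b$
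times. A partition is \emph{$b$-regular} if no part occurs $b$ or more times. Let
$\cR_n(b)$ be the set of partitions of $n$ with no part divisible by $b$. It has
the same size as the set of $b$-regular partitions of $n$.

Let $\Mb$ be the Mullineux involution on $b$-regular partitions. Define two
permutations of $\cP_n$ by
$$\mathcal{T}_b(\mu\cup b\rho)=\mu\cup b\rho^\Tr,\qquad
\mathcal{W}_b(\lambda\cup b\star\rho)=\lambda^{\Mb\Tr}+b\rho ,$$
where $\mu$ has no part divisible by $b$ and $\lambda$ is $b$-regular. Both are
the identity if $b>n$. The \emph{walls} are the reduced fractions $a/b\in(0,1)$
with $b\le n$. They cut $[0,1]$ into \emph{Farey intervals}. For such an interval
$I$, let $B^1_I$ be the composition of the maps $\mathcal{T}_b$ over the walls
$a/b$ from $0$ to the left endpoint of $I$ inclusive, taken in increasing order.
Define $B_I^2$ in the same way from the maps $\mathcal{W}_b$. These are the two
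algorithms of \cite[Appendix A]{DY}.

\subsection{Cherednik Algebras and Their Weights}
Let $\kk$ be an algebraically closed field of characteristic $p$, and let $c$ be
an integer with $0<c<p$. The algebra $H_n$ is generated by $\Sym_n$, commuting
elements $x_1,\dots,x_n$ and commuting elements $y_1,\dots,y_n$. The group
permutes both families, and
$$[y_i,x_j]=c\,s_{ij}\quad(i\ne j),\qquad [y_i,x_i]=1-c\sum_{j\neq i}s_{ij}.$$
We have $H_n=\kk[x]\otimes\kk\Sym_n\otimes\kk[y]$. Put
$\delta=\prod_{i<j}(x_i-x_j)$, let $D$ be the Weyl algebra
$\kk\langle x,\partial\rangle$ with $\delta$ inverted, and put
$\mathcal{D}=D\rtimes\Sym_n$. Then $H_n$ embeds in $\mathcal{D}$ by
$$y_i=\partial_i-c\sum_{j\ne i}(x_i-x_j)^{-1}(1-s_{ij}).$$

Let $\cO_n$ be the category of finite-dimensional $H_n$-modules on which all $x_i$
and $y_i$ are nilpotent. For a $\kk\Sym_n$-module $V$ we have the Verma module
$\Delta(V)=\kk[x]\otimes V$, in which the $y_i$ kill $V$. If $V$ is simple, then
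$\Delta(V)$ has a unique simple quotient in $\cO_n$, said to have \emph{lowest
weight} $V$. It is graded, with $\deg x_i=1$ and $\deg y_i=-1$, and every simple
object of $\cO_n$ arises in this way from a unique $V$; see \cite{BC}. We write
$S^\lambda$ for the Specht modules and $D^\lambda$, with $\lambda$ $p$-regular,
for the simple $\kk\Sym_n$-modules. Recall that $[S^\lambda:D^\lambda]=1$, and
that $[S^\gamma:D^\lambda]=0$ unless $\gamma\trianglelefteq\lambda$.

The Dunkl--Opdam elements $u_i=x_iy_i-c\sum_{j<i}s_{ij}$ commute. Together with
the transpositions $s_i=s_{i,i+1}$ they generate the degenerate affine Hecke
algebra $\cA_n$, with relations
\begin{equation}\label{aha}
s_iu_i=u_{i+1}s_i+c,\qquad s_iu_j=u_js_i\quad(j\neq i,i+1).
\end{equation}
The element $\pi=x_1s_1\cdots s_{n-1}$ satisfies
\begin{equation}\label{pi}
\pi u_i=u_{i+1}\pi,\quad \pi u_n=(u_1-1)\pi,\quad \pi s_j=s_{j+1}\pi,\quad
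\pi^2s_{n-1}=s_1\pi^2
\end{equation}
for $i<n$ and $j<n-1$. Conversely, an $\cA_n$-module with an invertible operator
$\pi$ satisfying \eqref{pi} is an $H_n$-module, with $y_1=x_1^{-1}u_1$
\cite{Su,GSV}. These identities hold over $\Z[c]$.

A \emph{weight} of a finite-dimensional $\cA_n$-module $M$ is a word
$w=w_1\cdots w_n$ such that the joint generalized eigenspace $M_w$ of
$u_1,\dots,u_n$ is nonzero. The \emph{character} is $\ch M=\sum_w(\dim M_w)\,w$.
We use three facts from \cite[Chapters 4 and 5]{Kl}.

\begin{Proposition}\label{hecke}
\begin{enumerate}
\item The character of the $\cA_{n_1+n_2}$-module induced from $M_1\otimes M_2$ is
the shuffle product of $\ch M_1$ and $\ch M_2$.
\item If $w=z_1^{k_1}z_2^{k_2}\cdots$ is cut into blocks of equal letters, then
$k_1!\,k_2!\cdots$ divides $\dim M_w$.
\item The characters of the simple $\cA_n$-modules are linearly independent.
\end{enumerate}
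\end{Proposition}

The next statement is \cite[Theorem 5.1]{Gr} for generic complex $c$; see also
\cite{GSV}. It factors a characteristic polynomial defined over $\Z[c]$, so it
holds over every field.

\begin{Proposition}\label{verma}
The weights of $\Delta(S^\lambda)$, with multiplicity, are indexed by the
numberings $\square_1,\dots,\square_n$ of the boxes of $\lambda$ together with
integers $m_1,\dots,m_n\geq0$ such that the pairs $(m_i,i)$ increase
lexicographically along rows and down columns. The weight has letters
$m_i-c\ct(\square_i)$ and occurs in polynomial degree $\sum m_i$.
\end{Proposition}

\subsection{Characteristic Zero}
Let $\Lambda=\bigoplus\Lambda_n$ be the ring of symmetric functions over $\Q$,
with Schur functions $\sch_\lambda$ and power sums $P_j$. Consider the complex
Cherednik algebra with parameter $\pm1/b$, and identify the class of
$\Delta(S^\gamma)$ with $\sch_\gamma$. Let $\ell^\pm_\lambda\in\Lambda_n$ be the
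class of the simple module with lowest weight $S^\lambda$. Twisting by the sign
character shows that $\ell^-_\lambda$ is obtained from $\ell^+_{\lambda^\Tr}$ by
transposing all partitions. It is well known that
\begin{equation}\label{dom}
\ell^+_\lambda\in \sch_\lambda+\sum_{\gamma\vartriangleleft\lambda}\Z\sch_\gamma,
\qquad
\ell^-_\lambda\in \sch_\lambda+\sum_{\gamma\vartriangleright\lambda}\Z\sch_\gamma .
\end{equation}
Indeed, if the parameter is positive and $\gamma$ is the lowest weight of a
composition factor of $\Delta(S^\lambda)$, then Proposition \ref{verma} matches
the boxes of $\gamma$ with boxes of $\lambda$ of equal or larger content. This
forces $\gamma\trianglelefteq\lambda$.

For $b\geq2$ let $d_b$ be the decomposition map from $\Lambda_n$ to the rational
Grothendieck group of the Hecke algebra of $\Sym_n$ at a primitive complex $b$-th
root of unity. Denote its simple modules by $D_b^\lambda$. The
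Knizhnik--Zamolodchikov functor \cite{GGOR} is a quotient functor inducing $d_b$,
and the sign twist sends $D_b^\lambda$ to $D_b^{\lambda^{\Mb}}$ \cite{Br}. With
\eqref{dom} this gives
\begin{equation}\label{KZ}
d_b(\ell^-_\lambda)=[D_b^\lambda],\qquad
d_b(\ell^+_{\lambda^\Tr})=[D_b^{\lambda^{\Mb}}]
\end{equation}
for $b$-regular $\lambda$. For all other $\lambda$ both left sides are zero.

\section{Balanced Words and the Main Theorem}\label{secmain}

We make the combinatorial definitions for any coprime integers $0<c<N$, because
composite $N$ will be needed in Section \ref{secwall}. Words have letters in
$\Z/N$. For an integer $m$, let $r(m)\in\{0,\dots,N-1\}$ be the residue of $mc$.

Let $X=\Z^{\Z/N}/\Z(1,\dots,1)$ be the weight lattice of $SL_N$, spanned by
$e_0,\dots,e_{N-1}$, with its usual dominance order $\le$. For $Q\subset\Z/N$ put
$e_Q=\sum_{z\in Q}e_z$. The fundamental weights are
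$\omega_r=e_{\{0,\dots,r-1\}}$, and $e_Q\le\omega_{|Q|}$. Put
$A_z=e_z+e_{z+1}+\dots+e_{z+c-1}$. For a word $w$ of length $m$ and $0\le t\le m$,
define
$$f_t(w)=\sum_{i\le t}A_{w_i}+\sum_{i>t}A_{w_i+1},\qquad \wt(w)=f_m(w).$$
Then $f_t-f_{t-1}=e_{w_t}-e_{w_t+c}$, and $f_0$ is obtained from $f_m$ by raising
all indices by one.

\begin{Definition}
A nonempty word $w$ is \emph{balanced} if every $f_t(w)\in X$ has the form
$e_{Q_t}$. Let $E_m$ be the sum of the balanced words of length $m$. For a
partition $\kappa$, let $E_\kappa$ be the shuffle product of the $E_{\kappa_i}$,
and let $E_\kappa(w)$ be the coefficient of $w$ in it.
\end{Definition}

Thus $E_\kappa(w)$ counts the ways to split $w$ into balanced subwords of lengths
$\kappa_1,\kappa_2,\dots$. If $N\mid m$, every $f_t$ of a balanced word of length
$m$ would be zero, so $E_m=0$. Otherwise $|Q_t|=r(m)$.

Think of $Q$ as a set of sites occupied by particles. The letter $z$ moves a
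particle from $z+c$ to $z$, which is legal if $z+c$ is occupied and $z$ is empty.
Then \emph{a word is balanced if and only if it is a legal sequence of moves from
some set $Q$ to $Q-1$}. For the ``if'' part, note that $f_0-e_Q$ is then invariant
under raising indices, hence zero. In particular, adjacent letters of a balanced
word are different.

\begin{Definition}\label{order}
Let $\mu\in\cR_n(N)$. Put $\omega(\mu)=\sum_i\omega_{r(\mu_i)}$. For $0<r<N$, let
$\nu^r(\mu)$ be the partition formed by the numbers $\lfloor\mu_i/N\rfloor$ with
$r(\mu_i)=r$. Write $\mu\preceq\kappa$ if either $\omega(\mu)<\omega(\kappa)$, or
$\omega(\mu)=\omega(\kappa)$ and, for each $r$, the partition $\nu^r(\mu)$ has the
same size as $\nu^r(\kappa)$ and dominates it.
\end{Definition}

These data determine $\mu$, so $\preceq$ is a partial order. If $N>n$, then
$\omega(\mu)$ alone determines $\mu$.

We attach a word $w^\mu$ to $\mu\in\cR_n(N)$. Let $\bar\mu_i$ be the remainder of
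$\mu_i$ modulo $N$. For $j\geq1$, let $\alpha_j$ be the number of $i$ with
$\bar\mu_i>j$ and $r(j)>r(\mu_i)$. Let $\beta_j$ be the number of $i$ with
$\bar\mu_i>j$ and $r(j)<r(\mu_i)$. If $\mu$ has $l$ parts, put
$$w^0=\cdots(2c)^{\alpha_2}\,c^{\alpha_1}\,0^{\,l}\,c^{\beta_1}\,(2c)^{\beta_2}\cdots.$$
The letter $(N-1)c$ does not occur in $w^0$. For $0<r<N$, choose a word $v_r$
containing each letter once, in which $z-c$ precedes $z$ exactly when
$z\in\{0,\dots,r-1\}$. It exists because these conditions define an acyclic
orientation of a cycle. Let $v_r^{(k)}$ be $v_r$ with each letter replaced by a
block of $k$ copies. Then $w^\mu$ is $w^0$ followed, in any fixed order, by one
factor $v_r^{(k)}$ for each $r$ and each column of $\nu^r(\mu)$, where $k$ is the
length of the column. Let $h_\mu$ be the product of the factorials of the sizes of
all the blocks used.

\begin{Example}
Take $N=5$, $c=2$ and $\mu=(3,2)$. Then $r(3)=1$ and $r(2)=4$, so
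$\omega(\mu)=\omega_1+\omega_4$. We get $w^\mu=42002$ and $h_\mu=2$. This word
splits in two ways into the balanced words $420$ and $02$. The first carries
$\{1\}$ to $\{0\}$, and the second carries $\{1,2,3,4\}$ to $\{0,1,2,3\}$.
\end{Example}

\begin{Theorem}[Main theorem]\label{main}
Let $p$ be any prime, let $0<c<p$, and take $N=p$.
\begin{enumerate}
\item The character map is an isomorphism from $\bigoplus_{n\geq0}K_0(\cO_n)$ onto
the ring generated by the $E_m$ under the shuffle product. This is a polynomial
ring over $\Z$ in the $E_m$ with $p\nmid m$.
\item The simple objects of $\cO_n$ have a unique labeling $L(\mu)$,
$\mu\in\cR_n(p)$, such that
$$E_\kappa=\sum_{\mu\preceq\kappa}d_{\kappa\mu}\ch L(\mu),\qquad
d_{\kappa\mu}\in\Z_{\geq0},\quad d_{\kappa\kappa}=1.$$
For a one-part partition, $\ch L((m))=E_m$.
\item The module $L(\kappa)$ has highest weight $\omega(\kappa)$. That is, all its
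weights $w$ satisfy $\wt(w)\le\omega(\kappa)$, and $w^\kappa$ is a weight with
$\wt(w^\kappa)=\omega(\kappa)$. The word $w^\mu$ has multiplicity $h_\mu$ in
$L(\mu)$, and occurs in $L(\kappa)$ only if $\mu\preceq\kappa$.
\end{enumerate}
\end{Theorem}

The proof needs a triangularity statement about words, a module with character
$E_m$, and a way to multiply modules.

\begin{Lemma}\label{extremal}
Let $N$ be arbitrary, $\mu\in\cR_n(N)$ and $\kappa\in\cP_n$. Then
$E_\kappa(w^\mu)=0$ unless $\kappa\in\cR_n(N)$ and $\mu\preceq\kappa$. Moreover
$E_\mu(w^\mu)=h_\mu$.
\end{Lemma}

\begin{proof}
We have $A_0+A_c+\dots+A_{(m-1)c}=\omega_{r(m)}$ for $0<m<N$, and the sum of all
$A_z$ is zero in $X$. Hence $f_t(w^\mu)=\omega(\mu)$ whenever $t$ is the end of
$w^0$ or of one of the later factors.

Split $w^\mu$ into balanced subwords of lengths $\kappa_i$. Then
$\kappa\in\cR_n(N)$; put $r_i=r(\kappa_i)$. The vector $f_t(w^\mu)$ is the sum of
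the corresponding vectors $e_Q$ of the subwords, so $\omega(\mu)\le\omega(\kappa)$.
Suppose that equality holds. Then the $\bar\kappa_i$ are a rearrangement of the
$\bar\mu_i$, and the $i$-th subword has $Q=\{0,\dots,r_i-1\}$ at the end of every
factor. It therefore starts from $\{1,\dots,r_i\}$.

Consider its letters in $w^0$. They satisfy $\sum(e_z-e_{z+c})=e_0-e_{r_i}$, which
determines their multiplicities up to a common constant. Since $(N-1)c$ is absent,
they are $0,c,\dots,(\bar\kappa_i-1)c$, each once. For $0<j<\bar\kappa_i$, the
site $jc$ is emptied by the letter $(j-1)c$ and filled by the letter $jc$. So the
moves are legal if and only if $(j-1)c$ precedes $jc$ precisely when the site $jc$
is initially occupied, that is, when $r(j)<r_i$. All letters $(j-1)c$ lie between
the two blocks of letters $jc$, so this determines the block from which each
letter is taken. By the choice of $\alpha_j$ and $\beta_j$, each block is used by
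as many subwords as it has letters.

In a factor $v_r^{(k)}$, the subword returns to its starting set, so it uses all
letters equally often. It takes at most one letter from each block. Hence it takes
nothing or a copy of $v_r$, and the latter is legal exactly when $r=r_i$. It must
take $\lfloor\kappa_i/N\rfloor$ such copies in all.

Thus $E_\kappa(w^\mu)$ is $h_\mu$ times the product over $r$ of the number of
$0$--$1$ matrices with row sums $\nu^r(\kappa)$ and column sums
$\nu^r(\mu)^\Tr$. By the Gale--Ryser theorem this number is zero unless
$\nu^r(\kappa)\trianglelefteq\nu^r(\mu)$, and it is one in case of equality.
\end{proof}

For the rest of this section $N=p$. Let $\cN_n$ be the category of
finite-dimensional $H_n$-modules on which the $x_i$ are invertible and the $y_i$
are nilpotent.

\begin{Lemma}\label{generator}
If $p\nmid m$, then $E_m$ is the character of a module in $\cN_m$.
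\end{Lemma}

\begin{proof}
Take a basis $[w]$ indexed by the balanced words of length $m$, and put $[w]=0$
for other words. Define $u_i[w]=w_i[w]$ and
\begin{equation}\label{action}
s_i[w]=\varrho\,[w]+(1+\varrho)[s_iw],\quad \varrho=\frac{c}{w_i-w_{i+1}},\qquad
\pi[w]=[(w_m+1)\,w_1\cdots w_{m-1}].
\end{equation}
The rotation used for $\pi$ turns $f_t$ into $f_{t+1}$ for $t<m$, so it permutes
the balanced words. If $w_i-w_{i+1}\neq\pm c$, the two moves involve disjoint
sites, and $s_iw$ is balanced. If $w_i-w_{i+1}=\pm c$, one move fills a site which
the other empties, and $s_iw$ is not balanced. All the required relations except
the braid relation of length three now follow directly.

For that relation, if $p=2$ then every $s_i$ acts as $1$. Let $p>2$. Between two
letters $z$ of a balanced word both $z+c$ and $z-c$ must occur, so any three
consecutive letters are distinct. On all six orderings of three distinct letters,
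\eqref{action} defines the usual principal series module of $\cA_3$. For each pair
$\{z,z+c\}$ among the letters, the orderings with $z$ before $z+c$ span a
submodule. So the orderings with a prescribed relative order on every such pair
span a subquotient. The reorderings that keep our word balanced form exactly such
a set, which proves the braid relation.

We obtain an $H_m$-module with invertible $x_i$. Represent the letters by
$0,\dots,p-1$ and call their sum the height. The group $\Sym_m$ preserves height.
The operator $\pi^{-1}u_1$ kills $[w]$ if $w_1=0$ and lowers its height by one
otherwise. Since $y_i\in\Sym_m\pi^{-1}u_1\Sym_m$, each $y_i$ is nilpotent.
\end{proof}

\begin{Lemma}\label{center}
For every symmetric polynomial $g$ we have
$g(y_1^p,\dots,y_n^p)=g(\partial_1^p,\dots,\partial_n^p)$ in $\mathcal{D}$.
\end{Lemma}

\begin{proof}
The element $g(x_1^p,\dots,x_n^p)$ commutes with the Dunkl operators, so it is
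central in $H_n$. By the anti-automorphism exchanging $x_i$ and $y_i$, so is
$Z_c=g(y_1^p,\dots,y_n^p)$. As $Z_c$ commutes with each $x_i^p$, it lies in $D$.
Put $\mathbf e=\sum_{\sigma\in\Sym_n}\sigma$. For any symmetric polynomial $G$,
the Dunkl operators at parameters $c$ and $c-1$ satisfy
$G(y^{(c)})\,\delta\,\mathbf e=\delta\,G(y^{(c-1)})\,\mathbf e$ \cite{He}, an
identity over $\Z[c]$. Since $Z_c$ commutes with $\delta$, we get $Z_c=Z_{c-1}$.
Hence $Z_c=Z_0$.
\end{proof}

\begin{Proposition}\label{product}
\begin{enumerate}
\item Every module in $\cN_n$ has the same character as some module in $\cO_n$.
\item If $M_1\in\cN_{n_1}$ and $M_2\in\cN_{n_2}$, then the shuffle product of
their characters is the character of a module in $\cN_{n_1+n_2}$.
\end{enumerate}
\end{Proposition}

\begin{proof}
Let $R\subset\kk(t)$ be the local ring at a point $t_0\in\kk$. Consider a
finite-dimensional $H_n\otimes\kk(t)$-module on which the $y_i$ are nilpotent and
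the eigenvalues of the $x_i$ lie in $R$. The image of
$R[x]\otimes R\Sym_n\otimes R[y]$ in its endomorphism ring is finite over $R$, so
the module has an $H_n$-stable $R$-lattice.

For $M\in\cN_n$, let $M^t$ be $M\otimes\kk(t)$ twisted by $x_i\mapsto tx_i$,
$y_i\mapsto t^{-1}y_i$. This twist fixes the $u_i$. Reducing a lattice in $M^t$ at
$t=0$ proves (1).

For (2), put $n=n_1+n_2$. Write $i\nsim j$ if exactly one of $i,j$ is at most
$n_1$. Let $H'\subset\mathcal{D}$ be $H_{n_1}\otimes H_{n_2}$ with all $x_i-x_j$,
$i\nsim j$, inverted, and let $y_i'$ be its Dunkl operators. Since
$$y_i=y_i'-c\sum_{j\nsim i}(x_i-x_j)^{-1}(1-s_{ij}),$$
the free right $H'$-module $\mathcal B=\kk\Sym_n\cdot H'\subset\mathcal{D}$ is
stable under left multiplication by $H_n$. This is the construction of \cite{BE}.
Put
$$M(t)=\mathcal B\otimes_{H'}(M_1\otimes M_2^t).$$
By Lemma \ref{center}, applied to $n$, $n_1$ and $n_2$, a symmetric polynomial in
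the $y_i^p$ equals the same polynomial in the $y_i'^{\,p}$ and is central in
$\mathcal D$. So the $y_i$ are nilpotent on $M(t)$.

Consider $\det(\xi_0-\sum\xi_iu_i)$ on $M(t)$, a polynomial in the $\xi_i$ with
coefficients in $\kk(t)$. By the existence of lattices, it is regular at every
$t_0\in\kk$. For $v\in M_1\otimes M_2^t$ we have
$$x_iy_i(1\otimes v)=1\otimes x_iy_i'v-c\sum_{j\nsim i}
\Big(1\otimes\frac{x_i}{x_i-x_j}v+s_{ij}\otimes\frac{x_j}{x_i-x_j}v\Big).$$
So in the obvious basis the matrices of the $u_i$ are regular at $t=0$ and at
$t=\infty$. The determinant is therefore independent of $t$.

At $t=0$ the formula gives $u_i(1\otimes v)=1\otimes(u_i'-cn_2)v$ for $i\le n_1$
and $u_i(1\otimes v)=1\otimes u_i'v$ for $i>n_1$, where the $u'_i$ are the
Dunkl--Opdam elements of the two factors. So the limit is the $\cA_n$-module
induced from $M_1\otimes M_2$, with the letters of $M_1$ shifted by
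$-cn_2\in\F_p$. This shift does not change $\ch M_1$, because the invertible
operator $\pi^{n_1}$ adds $1$ to all letters. By Proposition \ref{hecke}(1),
specializing $M(t)$ at a general $t\in\kk$ gives the required module.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Lemma \ref{generator} and Proposition \ref{product}, each $E_\kappa$ with
$\kappa\in\cR_n(p)$ is the character of a module in $\cO_n$. Let $d_{\kappa L}$ be
the multiplicity of the simple module $L$ in it. Put
$g_{L\mu}=\dim L_{w^\mu}/h_\mu$, which is a nonnegative integer by Proposition
\ref{hecke}(2). Then
$$G_{\kappa\mu}:=E_\kappa(w^\mu)/h_\mu=\sum_L d_{\kappa L}\,g_{L\mu}.$$
By Lemma \ref{extremal}, $G_{\mu\mu}=1$, and $G_{\kappa\mu}=0$ unless
$\mu\preceq\kappa$. So for each $\mu$ there is a unique simple module $L=L(\mu)$
with $d_{\mu L}=g_{L\mu}=1$. It follows that
$$d_{\kappa,L(\mu)}\le G_{\kappa\mu},\qquad g_{L(\kappa),\mu}\le G_{\kappa\mu}.$$
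If $L(\mu)=L(\kappa)$, then $\mu\preceq\kappa\preceq\mu$. Hence the $L(\mu)$ are
distinct, and by counting they are all the simple objects. Both $d$ and $g$ are
unitriangular, which gives (1), the expansion in (2) and the last sentence of (3).
The labeling is unique, because only one ordering of the columns of a
unitriangular matrix has no zero on the diagonal.

If $\mu\preceq(m)$, then $\omega(\mu)=\omega_{r(m)}$ because this weight is
minuscule, and so $\mu=(m)$. Thus $E_m$ is a simple character. Finally, a weight
$w$ of $L(\kappa)$ occurs in $E_\kappa$. So $\wt(w)$ is a sum of vectors $e_{Q_i}$
with $|Q_i|=r(\kappa_i)$, and $\wt(w)\le\omega(\kappa)$.
\end{proof}

\begin{Remark}\label{sign}
Twisting by the sign character replaces $c$ by $p-c$ and fixes the $u_i$. The
balanced words for $c$ and $p-c$ are the same, as one sees by exchanging particles
and empty sites. So the twist preserves the labels $\mu$.
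\end{Remark}

\section{Lowest Weights and Wall-Crossing}\label{secwall}

Define $\Phi_{c/p}(\mu)$ by requiring that $L(\mu)$ have lowest weight
$D^{\Phi_{c/p}(\mu)}$. By Theorem \ref{main}, $\Phi_{c/p}$ is a bijection from
$\cR_n(p)$ to the $p$-regular partitions of $n$.

\begin{Theorem}\label{dictionary}
Let $p$ be any prime and $0<c<p$. Let $I=[\alpha,\beta]$ be the Farey interval
with $\alpha<c/p\le\beta$. Then
$$\Phi_{c/p}\big(B_I^1(\lambda)\big)=B^2_I(\lambda^\Tr)$$
for all $\lambda\in\cP_n$ with $B^1_I(\lambda)\in\cR_n(p)$.
\end{Theorem}

To compare different primes, we first describe the multiplicities of weights in a
way that depends only on the real number $c/p$.

\subsection{Points on a Circle}
Let $0<\theta<1$. A set $U$ of $n$ points of $\R/\Z$ is \emph{generic} if no two
of its points differ by $\theta$ and no point equals $j\theta$ with $|j|<n$. It is
\emph{balanced} if the points of $U$ and of $U+\theta$ alternate around the
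circle. Equivalently, the function
$$f_U(x)=\#\{u\in U: x\in[u,u+\theta)\}$$
takes only two values. Let $E_\kappa(U)$ be the number of ways to split $U$ into
balanced subsets of sizes $\kappa_1,\kappa_2,\dots$.

Suppose that $\theta=c/N$ and that $U=\{(w_i+\phi_i)/N\}$, with integers
$0\le w_i<N$ and $0<\phi_1<\dots<\phi_n<1$. Then $U$ is generic, and we call $w$
\emph{the word of $U$}. Every generic set has a word after a small perturbation.
If exactly $t$ of the $\phi_i$ are less than $\phi\in(0,1)$, and none equals
$\phi$, the values $f_U((z+\phi)/N)$ are the coordinates of $f_t(w)$. Hence $U$ is
balanced exactly when $w$ is, and $E_\kappa(U)=E_\kappa(w)$.

Let $V$ be the vector space over $\Q((q))$ with basis $\Delta_\lambda$,
$\lambda\in\cP_n$. For generic $U$ define a linear form on $V$ by
$$\langle U,\Delta_\lambda\rangle=\sum_\xi q^{\sum_\square\lfloor\xi(\square)\rfloor}.$$
The sum is over the maps $\xi$ from the boxes of $\lambda$ to $\R$ that induce a
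bijection onto $U$, and for which $\xi(\square)+\theta\ct(\square)$ is positive
and increases along rows and down columns. For generic $U$ none of these
inequalities can become an equality. So
\begin{equation}\label{local}
E_\kappa(U)\text{ and }\langle U,\cdot\,\rangle
\text{ are locally constant in the generic pair }(U,\theta).
\end{equation}
Give $q^j\Delta_\lambda$ the \emph{$\theta$-degree} $j-\theta\ct(\lambda)$. The
\emph{initial term} of an element of $V$ is the sum of its terms of least
$\theta$-degree.

Now let $\theta=c/p$. Grade $\Delta(S^\lambda)$ so that it begins in degree
$-c\ct(\lambda)$, and let $q$ denote the shift of degree by $p$. The Euler element
$\sum u_i$ acts in degree $d$ by $d\bmod p$, and each simple module has such a
grading, unique up to powers of $q$. Taking graded composition factors therefore
gives a linear map
\begin{equation}\label{dec}
V\longrightarrow\Q((q))\otimes K_0(\cO_n),\qquad
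\Delta_\lambda\longmapsto[\Delta(S^\lambda)].
\end{equation}
Let $U$ have word $w$. Substituting
$\xi(\square_i)=(m_i+\phi_i)/p-\theta\ct(\square_i)$ in Proposition \ref{verma}
shows that the coefficient of $q^j$ in $\langle U,\Delta_\lambda\rangle$ is the
multiplicity of $w$ in degree $\sum w_i+pj$. So $\langle U,\cdot\,\rangle$ factors
through \eqref{dec} and computes the graded multiplicity of $w$.

If $p>n$, then \eqref{dec} is unitriangular with respect to degree, hence
invertible. In this case $L(\mu)$ is represented by a vector $F_\mu\in V$ with
initial term $\Delta_{\Phi_\theta(\mu)}$. Each $\langle U,F_\mu\rangle$ is a
Laurent polynomial with nonnegative coefficients, and
\begin{equation}\label{count}
E_\kappa(U)=\sum_\mu d_{\kappa\mu}\,\langle U,F_\mu\rangle\big|_{q=1}.
\end{equation}

\subsection{Proof of Theorem \ref{dictionary}}
We let $c$ and $p$ vary, and study $\Phi_\theta$ for $\theta=c/p$ near a fixed
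real number $\theta_0$. We will twice use the fact that a permutation $\sigma$ of
a finite poset with $\sigma(\mu)\preceq\mu$ for all $\mu$ is the identity.

\medskip
Step 1. \emph{Subspaces that do not depend on $\theta$.}

Let $0<\theta_0<1$. If $\theta_0=a/b$ in lowest terms, put $\cR=\cR_n(b)$. Let
$\preceq_0$ and $w^\mu$ be the order and the words for $(c,N)=(a,b)$, and choose a
set $U_\mu$ with word $w^\mu$ for each $\mu\in\cR$.

If $\theta_0$ is irrational, take $\cR=\cP_n$, $\preceq_0$ and $w^\mu$ from a
reduced fraction $a/b$ with $b>n$ in the same Farey interval. The letters of
$w^\mu$ are $j_1a,\dots,j_na$ with $0\le j_i<n$. Put
$U_\mu=\{j_i\theta_0+i\eta\}$ with $\eta>0$ small. The cyclic order of
$0,\theta,\dots,n\theta$ is constant inside a Farey interval, so again
$E_\kappa(U_\mu)=E_\kappa(w^\mu)$.

Let $V^0\subset V$ be the common kernel of the forms
$\langle U_\kappa,\cdot\,\rangle$ with $\kappa\in\cR$. For $\mu\in\cR$, let
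$V^\mu$ be the common kernel of those with $\kappa\not\preceq_0\mu$. By
\eqref{local}, these spaces are the same for all $\theta$ near $\theta_0$.

\begin{Claim}\label{flag}
Let $\theta=c/p$ be close to $\theta_0$, with $p>n$. Then $V^0$ is spanned by the
$F_\kappa$ with $\kappa\notin\cR$. The space $V^\mu$ is spanned by these together
with the $F_\kappa$ for which $\kappa\in\cR$ and $\kappa\preceq_0\mu$.
\end{Claim}

By \eqref{local}, \eqref{count} and Lemma \ref{extremal}, we have
$\langle U_\mu,F_\kappa\rangle=0$ unless $\kappa\in\cR$ and $\mu\preceq_0\kappa$.
At $q=1$ this matrix has the same rank as $(E_\kappa(U_\mu))$, namely $|\cR|$. So
its diagonal entries are nonzero, and the claim follows.

\medskip
Step 2. \emph{Approaching a rational point.}

In Steps 2--4, $\theta_0=a/b$ is a reduced fraction in $[0,1)$. By Dirichlet's
theorem there are arbitrarily large primes $p$ for which $c=(ap+1)/b$ is an
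integer. Then $\theta=c/p=\theta_0+\varepsilon$ with $\varepsilon=1/(bp)$, and
$c=1/b$ in $\F_p$. Write $\Phi^+$ for $\Phi_\theta$ at a sufficiently large such
prime. If $\theta_0>0$, define $\Phi^-$ in the same way from $c=(ap-1)/b$.

Adjoin $q^{1/b}$ to the scalars and identify $V$ with $\Lambda_n((q^{1/b}))$ by
$$\sch_\lambda=q^{\theta_0\ct(\lambda)}\Delta_\lambda .$$
The $\theta$-degree of $q^j\sch_\gamma$ is $j\mp\varepsilon\ct(\gamma)$. Rescale
$F_\mu$ to have initial term $\sch_\lambda$, where $\lambda=\Phi^\pm(\mu)$. Then
for large $p$,
\begin{equation}\label{limit}
F_\mu\in\ell^\pm_\lambda+q^{1/b}\Lambda_n[[q^{1/b}]].
\end{equation}
Indeed, negative powers of $q$ cannot occur, since they have smaller
$\theta$-degree. Count degrees from the bottom of $L(\mu)$. The terms
$q^0\sch_\gamma$ are Verma modules beginning in bounded degree, and all other
terms begin in degree at least $p/b-O(1)$. So the constant term is determined by
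the graded $\Sym_n$-character of $L(\mu)$ in bounded degree. This character is
given by the ranks of the contravariant form on the isotypic components of
$\Delta(S^\lambda)$, which for large $p$ are the same as in characteristic zero.

\medskip
Step 3. \emph{Parts divisible by $b$.}

\begin{Claim}\label{singular}
If $\mu$ has no part divisible by $b$, then $\Phi^+(\mu)^\Tr$ and $\Phi^-(\mu)$
are $b$-regular, and for every partition $\rho$,
$$\Phi^+(\mu\cup b\rho)=\Phi^+(\mu)+b\rho^\Tr,\qquad
\Phi^-(\mu\cup b\rho)=\Phi^-(\mu)\cup b\star\rho .$$
\end{Claim}

The rule $\lambda\mapsto\lambda+b\nu$ is the one obeyed by the Heisenberg functors
of \cite{ShV,BL}. We do not use these functors, and argue with characters. By
Remark \ref{sign} it is enough to treat $\Phi^+$. All sizes below are at most $n$,
and the implied constants depend only on $n$ and $b$.

Call a generic set $U$ \emph{clear} if its distance from $\frac1b\Z$ exceeds
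$n\varepsilon$. Let $\preceq$ be the order for $(c,p)$. Adding a constant to all
letters does not change the multiplicity of a word in any $E_\kappa$, hence in any
simple module. So, by Theorem \ref{main}(3), a suitable rotation of a set with
word $w^\kappa$ (for $N=p$) is a clear set $U^\kappa$ with the following property.
\begin{itemize}
\item[$(*)$] If $\kappa$ is $\preceq$-maximal among the labels occurring in
$F=\sum g_\mu F_\mu$, then $\langle U^\kappa,F\rangle\neq0$.
\end{itemize}

Let $\mathcal H$ be the algebra generated over $\Q((q^{1/b}))$ by
$P_b,P_{2b},\dots$. We show that for clear $U$, for $G\in\mathcal H$ and for any
$F$:
\begin{itemize}
\item[(a)] $\langle U,GF\rangle=\sum_{U=U'\sqcup U''}\langle U',G\rangle\langle U'',F\rangle$;
\item[(b)] $\langle U,G\rangle=0$ unless $U$ becomes a union of regular $b$-gons,
with multiplicities, when each point is moved by at most $n\varepsilon$.
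\end{itemize}
Here a pairing is zero if the size of the set differs from the degree. Statement
(a) is a form of the loop Murnaghan--Nakayama rule; compare \cite{Ro}.

Take commuting variables $Y_u$, $u\in U$, with $Y_u^2=0$. Put
$\langle F\rangle=\sum_{U'\subset U}\langle U',F\rangle\prod_{u\in U'}Y_u$. In the
definition of the pairing, substitute $\tau=\xi+\theta_0\ct$. Since $U$ is clear,
the positivity condition says that $\tau$ takes values in the set $Z$ of positive
real numbers congruent to a point of $U$ modulo $\frac1b\Z$. Thus
$\langle\sch_\lambda\rangle$ is a sum over the fillings $\tau:\lambda\to Z$ for
which $\tau+\varepsilon\ct$ increases along rows and down columns. A box
contributes the factor $q^{\tau-u}Y_u$, where $u$ is the fractional part of
$\tau-\theta_0\ct$ and $Y_u=0$ for $u\notin U$. This factor depends on the content
only modulo $b$.

For $i\le j$, let $g_{ij}$ be the corresponding sum for a single row with contents
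$i+1,\dots,j$. Then $g$ is an upper unitriangular $\Z\times\Z$ matrix with
finitely many nonzero diagonals, and $g_{i+b,j+b}=g_{ij}$. The Jacobi--Trudi
identity for content-dependent weights \cite[9th variation]{Ma}, which follows
from the usual nonintersecting path argument, gives
$\langle\sch_\lambda\rangle=\det(g_{-j,\lambda_i-i})$. In other words, let
$\Gamma(g)$ be the action of $g$ on $\Lambda$, viewed as the semi-infinite wedge
space. Then $\langle F\rangle$ is the coefficient of $\sch_\emptyset$ in
$\Gamma(g)F$.

On the wedge space, multiplication by $P_{bk}$ is the action of the shift matrix
$i\mapsto i+bk$, which commutes with $\log g$. Commuting band matrices act with a
scalar commutator \cite[Lectures 4--6]{KR}. Hence
$$\Gamma(g)P_{bk}\Gamma(g)^{-1}=P_{bk}+\psi_k(g),$$
where the scalar $\psi_k(g)$ is additive on products of such periodic matrices. So
$\langle P_{bk}F\rangle=\psi_k(g)\langle F\rangle$ and
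$\psi_k(g)=\langle P_{bk}\rangle$. This proves (a).

For (b), cut $Z$ into clusters $C_1<C_2<\cdots$ at all gaps longer than
$\varepsilon$. Each cluster has diameter at most $n\varepsilon$. Along a row,
$\tau$ drops by less than $\varepsilon$ at each step, so it never returns to an
earlier cluster. Therefore $g=g_{C_1}g_{C_2}\cdots$, a $q$-adically convergent
product in which $g_C$ uses only entries from $C$. It follows that
$\langle P_{bk}\rangle=\sum_C\psi_k(g_C)$. Now $P_{bk}$ is an alternating sum of
hook Schur functions, and the contents of a hook of size $bk$ are $bk$ consecutive
integers. So each set occurring in $\psi_k(g_C)$ lies within $n\varepsilon$ of $k$
copies of one regular $b$-gon. Together with (a) this proves (b).

Next we identify $F_{(bk)}$. Let $\kappa$ be a maximal label occurring in a
homogeneous element $G\in\mathcal H$. By $(*)$ and (b), the function
$f_{U^\kappa}$ is constant outside $O(1)$ arcs of length $O(1/p)$. So all but
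$O(1)$ coordinates of $\omega(\kappa)$ are equal, and
$\|\omega(\kappa)\|^2=O(1)$. The norm is monotone on dominant weights, so this
bound holds for every label occurring in $G$. On the other hand, if $b\nmid m$,
then $r(m)/p$ stays away from $0$ and $1$, and
$\|\omega_{r(m)}\|^2=r(m)(p-r(m))/p$ tends to infinity. So every label occurring
in $G$ has all its parts divisible by $b$. Comparing dimensions, the part of
$\mathcal H$ of degree $bk$ is the span of the $F_{b\rho}$ with $\rho\in\cP_k$.

In particular $F_{(bk)}\in\mathcal H$. The algebra $\mathcal H$ has the basis of
plethysms $\sch_\nu\circ P_b$, each equal to $\sch_{b\nu}$ plus lower terms. So
\eqref{limit} gives $\Phi^+((bk))=b\nu$ for some $\nu\in\cP_k$. Let $w$ be the
word obtained by reading $-c\ct$ along the rows of $b\nu$. It is a weight of
$L((bk))$, so it is balanced. Since $bc=ap+1$, we have
$A_z+A_{z-c}+\dots+A_{z-(b-1)c}=e_{z+c-1}$ in $X$. Thus $f_b(w)$ is a sum of $k<p$
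of the vectors $e_z$. If $\nu_1\geq2$, the first two of them both equal $e_{c-1}$,
which is impossible for a balanced word. Hence $\Phi^+((bk))=(b^k)$.

We can now prove Claim \ref{singular} by induction on the size. Let
$\rho\ne\emptyset$ and consider
$$F=F_\mu\prod_iF_{(b\rho_i)} .$$
By \eqref{dom} and \eqref{limit}, its constant term is
$\sch_{\Phi^+(\mu)+b\rho^\Tr}$ plus lower terms. So the label $\kappa$ defined by
$\Phi^+(\kappa)=\Phi^+(\mu)+b\rho^\Tr$ occurs in $F$. By (a) and \eqref{count}, a
clear set $U$ with $\langle U,F\rangle\ne0$ satisfies $E_{\mu\cup b\rho}(U)\neq0$.
This has two consequences. First, by $(*)$ and Lemma \ref{extremal},
$\kappa\preceq\mu\cup b\rho$. Second, $\kappa$ has a part divisible by $b$. This
is trivial for $b=1$. For $b>1$, the sets of Step 1 are clear for large $p$, so
$F\in V^0$ and Claim \ref{flag} applies.

By induction $\Phi^+(\mu)^\Tr$ is $b$-regular, so the map
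$\mu\cup b\rho\mapsto\kappa$ is injective. It is therefore a permutation of the
partitions having a part divisible by $b$, and hence the identity. The images
under $\Phi^+$ of these partitions are exactly those whose transpose is not
$b$-regular. The remaining labels go to the remaining partitions, which completes
the induction.

\medskip
Step 4. \emph{Crossing a rational point, or stopping on it.}

Let $\theta_0=a/b>0$ and $\mu\in\cR$. Consider the space of constant terms of the
elements of $V^\mu\cap\Lambda_n[[q^{1/b}]]$. By Claim \ref{flag} and
\eqref{limit}, for either sign it is spanned by the
$\ell^\pm_{\Phi^\pm(\kappa)}$ with $\kappa\notin\cR$ or $\kappa\preceq_0\mu$.
Apply $d_b$. By \eqref{KZ} and Claim \ref{singular} we obtain
$$\{\Phi^-(\kappa):\kappa\preceq_0\mu\}=\{\Phi^+(\kappa)^{\Tr\Mb}:\kappa\preceq_0\mu\}.$$
Induction on $\preceq_0$ gives $\Phi^+(\mu)=\Phi^-(\mu)^{\Mb\Tr}$. This holds in
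every size, so Claim \ref{singular} yields
\begin{equation}\label{cross}
\Phi^+\circ\mathcal T_b=\mathcal W_b\circ\Phi^-\quad\text{on }\cP_n .
\end{equation}

Suppose in addition that $b$ is prime, so that $\Phi_{a/b}$ is defined. We show
that
\begin{equation}\label{stop}
\Phi_{a/b}=\Phi^-\quad\text{on }\cR_n(b).
\end{equation}
Let $\mu\in\cR$ and $\lambda=\Phi^-(\mu)$. Take the vector $F_\mu\in V^\mu$ from
the left of $a/b$, and apply to it the map \eqref{dec} for characteristic $b$ and
parameter $a$. In the image, the words $w^\kappa$ with $\kappa\not\preceq_0\mu$
have graded multiplicity zero. By Theorem \ref{main}(3), only simple modules with
labels $\kappa\preceq_0\mu$ occur.

By \eqref{limit}, the part of $F_\mu$ of least $\theta_0$-degree is
$\ell^-_\lambda$, up to a power of $q$. By \eqref{dom} and the triangularity of
$[S^\gamma:D^\lambda]$, the simple module with lowest weight $D^\lambda$ occurs in
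the image, with coefficient $1$ in that degree. So
$\Phi_{a/b}^{-1}(\Phi^-(\mu))\preceq_0\mu$ for all $\mu\in\cR$, which proves
\eqref{stop}.

\medskip
Step 5. \emph{Conclusion.}

Let $\theta_0\in(0,1)$ be a point that is not a wall, so that $\cR=\cP_n$. By
Claim \ref{flag}, for $\theta=c/p$ near $\theta_0$ the space $V^\mu$ has a basis
with initial terms $\Delta_{\Phi_\theta(\kappa)}$, $\kappa\preceq_0\mu$. So the
set $\{\Phi_\theta(\kappa):\kappa\preceq_0\mu\}$ indexes the unique Pl\"ucker
coordinate of $V^\mu$ of least $\theta$-degree. These sets, for all $\mu$,
determine $\Phi_\theta$.

The degrees of the Pl\"ucker coordinates are finitely many affine functions of
$\theta$ with integer coefficients. Hence $\Phi_\theta$ is constant on each side
of $\theta_0$ near $\theta_0$, and on a whole neighborhood if $\theta_0$ is
irrational. If $\theta_0=a/b$, then $b>n$, and \eqref{cross} and \eqref{stop} again
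give constancy on a neighborhood. The fractions $c/p$ are dense. So $\Phi_\theta$
has a constant value $\Phi_I$ on the interior of each Farey interval $I$.

Claim \ref{singular} for $\theta_0=0/1$ says that $\Phi_I(\lambda)=\lambda^\Tr$ on
the first interval. Applying \eqref{cross} at each wall gives
\begin{equation}\label{all}
\Phi_I(B_I^1(\lambda))=B_I^2(\lambda^\Tr)
\end{equation}
for every $I$. This proves the theorem for $p>n$. For $p\le n$, the point $c/p$ is
the right endpoint of $I$, and we use \eqref{stop}. \qed

\subsection{Two Consequences}
The first is Bezrukavnikov's conjecture \cite[Appendix A]{DY}, which asserts that
the two partitions compared below have the same size.

\begin{Corollary}
Let the right endpoint of $I$ be the wall $a/b$. Write
$B_I^1(\lambda)=\mu\cup b\rho$ with no part of $\mu$ divisible by $b$, and
$B^2_I(\lambda^\Tr)=\gamma\cup b\star\rho'$ with $\gamma$ $b$-regular. Then
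$\rho=\rho'$.
\end{Corollary}

\begin{proof}
Combine \eqref{all} with the formula for $\Phi^-$ in Claim \ref{singular}.
\end{proof}

The second characterizes the partitions $\lambda_I=B^2_I((n))$ studied by Dimakis
and Yue.

\begin{Corollary}
For every $p$ and $c$, exactly one simple object of $\cO_n$ has a weight whose
letters are all equal. Its lowest weight is $D^{\lambda_I}$, with $I$ as in
Theorem \ref{dictionary}.
\end{Corollary}

\begin{proof}
A constant word occurs in $E_\kappa$ only for $\kappa=(1^n)$, and $w^{(1^n)}=0^n$.
So the module is $L((1^n))$. The partition $(1^n)$ is fixed by $B^1_I$.
\end{proof}

\section{Invariant Vectors}\label{secinv}

The simple modules with a nonzero $\Sym_n$-invariant vector are the ones that
survive on passing to the spherical subalgebra. In terms of the labels $\mu$ they
can be recognized part by part.

\begin{Theorem}\label{spherical}
Let $p>n$ and $0<c<p$. Then $L(\mu)^{\Sym_n}\neq0$ if and only if
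$\mu_i+r(\mu_i)\le p$ for all $i$. Equivalently, $L(\mu)^{\Sym_n}=0$ if and only
if $c=-j/\mu_i$ in $\F_p$ for some $i$ and some $0<j<\mu_i$.
\end{Theorem}

Symmetric polynomials in the $u_i$ are central in $\cA_n$, so they act on
$M^{\Sym_n}$. Record their generalized eigenvalues in a polynomial $\chi(M)$ in
commuting variables $Y_z$, $z\in\F_p$, where the multiset $\{z_1,\dots,z_n\}$
contributes $Y_{z_1}\cdots Y_{z_n}$. Taking invariants is exact since $p>n$. So by
Proposition \ref{hecke}(3), $\chi(M)$ depends only on $\ch M$. By Proposition
\ref{hecke}(1) and Frobenius reciprocity,
$$\chi(E_\kappa)=\prod_i\chi_{\kappa_i},\qquad\text{where }\chi_m=\chi(E_m).$$

\begin{Lemma}\label{dimer}
For $0<m<p$ we have $\chi_m=\sum\prod_{z\in Z}Y_z$. The sum is over the pairs of
disjoint sets $Q,Z\subset\F_p$ with $|Z|=m$ such that the map which is
$z\mapsto z-1$ on $Q$, $z\mapsto z+c$ on $Z$, and the identity elsewhere, is a
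permutation of $\F_p$.
\end{Lemma}

\begin{proof}
As an $\cA_m$-module, the module \eqref{action} is a direct sum over the classes
of balanced words under swaps of adjacent letters that do not differ by $\pm c$. A
linear form $\varphi$ on one summand is $\Sym_m$-invariant if and only if
$(1-\varrho)\varphi[w]=(1+\varrho)\varphi[s_iw]$ for all $w$ and $i$. So $\varphi$
is determined by one value, and it vanishes if some word of the class has
$w_{i+1}=w_i+c$.

The words of a class are the linear extensions of the order on positions generated
by the relations $i<j$ with $w_j-w_i=\pm c$. Suppose that a letter $z$ precedes a
letter $z+c$. A saturated chain between them cannot consist only of steps $-c$,
since $m<p$. So some covering relation is a step $+c$. Its two letters can be made
adjacent, and $\varphi=0$.

Otherwise the letters are distinct, because $z+c$ must occur between two letters
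$z$. Then $\varphi[w]=\prod_{i<j}(1+c/(w_i-w_j))$ is a nonzero invariant form.
Such a class is determined by its set of letters $Z$. No site is emptied and later
filled, so $Z$ is disjoint from the starting set $Q$, and
$Q\sqcup Z=(Q-1)\sqcup(Z+c)$. Conversely, given such a pair, any ordering of $Z$
that puts $z+c$ before $z$ is a legal sequence of moves from $Q$ to $Q-1$.
\end{proof}

In the lemma $|Q|=r(m)$, so $\chi_m=0$ if $m+r(m)>p$. The remaining $\chi_m$ count
dimer covers of a hexagonal graph on a torus. The next statement is an instance of
the independence of the Hamiltonians of Goncharov and Kenyon \cite{GK}, and we
give a direct proof.

\begin{Lemma}\label{independent}
The polynomials $\chi_m$ with $0<m<p$ and $m+r(m)\le p$ are algebraically
independent.
\end{Lemma}

\begin{proof}
If $c=p-1$, they are elementary symmetric polynomials in the $Y_z$. Let
$c\ne p-1$. Then $m+r(m)\neq p$, and the symmetry $m\leftrightarrow p-m$ shows
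that there are $(p-1)/2$ values of $m$ to consider.

Work over $\mathbb C$. Let $J$ be the cyclic shift $e_z\mapsto e_{z+1}$ and let
$Y$ be the diagonal matrix of the $Y_z$. The permutations in Lemma \ref{dimer}
with given $|Q|$ and $|Z|$ all have the same sign \cite{LWW}. So the nonconstant
coefficients of
$$\Pi(\xi,\eta)=\det(Y+\eta J^{-c}+\xi J^{-c-1}),$$
as a polynomial in $\xi$ and $\eta$, are among $\prod Y_z$ and the $\pm\chi_m$.

Let $\zeta$ be a primitive $p$-th root of unity and write
$Y_z=1+\sum_{d\in\F_p}t_d\zeta^{dz}$. In an eigenbasis of $J$, the matrix has
off-diagonal entries $t_{j-i}$ and diagonal entries $t_0+l_j$, where
$$l_j=1+\eta\zeta^{cj}+\xi\zeta^{(c+1)j}.$$
By Chebotarev's theorem \cite{SL}, all minors of $(\zeta^{ij})$ are nonzero. So
for $1\le d\le(p-1)/2$ there is a point $(\xi,\eta)$ at which $l_0=l_d=0$ and no
other $l_j$ vanishes. At that point the term of lowest degree in $t$ of $\Pi$ is a
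nonzero multiple of $t_0^2-t_dt_{-d}$. The lowest term of $\Pi(0,0)-1$ is $pt_0$.
These $(p+1)/2$ forms are algebraically independent. So the algebra generated by
$\prod Y_z$ and the $\chi_m$ has transcendence degree $(p+1)/2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{spherical}]
Call $\mu$ good if $\mu_i+r(\mu_i)\le p$ for all $i$. If $\mu$ is not good, then
$\chi(E_\mu)=0$, so $L(\mu)^{\Sym_n}=0$. By Lemma \ref{independent}, the rank of
$\chi$ on $K_0(\cO_n)$ equals the number of good partitions. So
$\chi(L(\mu))\ne0$ for every good $\mu$.
\end{proof}

\appendix
\section{\texorpdfstring{The Case $n=5$}{The Case n=5} in Small Characteristic}\label{app}

Table \ref{tab} gives $\Phi_{c/p}(\mu)$, obtained from Theorem \ref{dictionary}
and the tables of \cite[Appendix A]{DY}. A dash means that $\mu$ has a part
divisible by $p$.

\begin{table}[ht]
\centering
\renewcommand\arraystretch{1.3}
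\caption{The lowest weight of $L(\mu)$ for $n=5$}\label{tab}
\begin{tabular}{|c||c|c|c|c|c|c|}
\hline
$\mu\ \backslash\ c/p$ & $1/5$ & $2/7$ & $1/3$ & $2/5$ & $3/7$ & $1/2$\\
\hline\hline
$(5)$ & -- & $(3,2)$ & $(3,2)$ & -- & $(5)$ & $(5)$\\ \hline
$(4,1)$ & $(2,1^3)$ & $(5)$ & $(5)$ & $(2^2,1)$ & $(2^2,1)$ & --\\ \hline
$(3,2)$ & $(2^2,1)$ & $(1^5)$ & -- & $(4,1)$ & $(3,1^2)$ & --\\ \hline
$(3,1^2)$ & $(3,1^2)$ & $(2,1^3)$ & -- & $(5)$ & $(4,1)$ & $(4,1)$\\ \hline
$(2^2,1)$ & $(3,2)$ & $(2^2,1)$ & $(2^2,1)$ & $(2,1^3)$ & $(1^5)$ & --\\ \hline
$(2,1^3)$ & $(4,1)$ & $(3,1^2)$ & $(3,1^2)$ & $(3,1^2)$ & $(2,1^3)$ & --\\ \hline
$(1^5)$ & $(5)$ & $(4,1)$ & $(4,1)$ & $(3,2)$ & $(3,2)$ & $(3,2)$\\ \hline
\end{tabular}
\end{table}

Two entries of the first row can be checked by hand from \eqref{action}. For $p=2$
the balanced words of length $5$ are $01010$ and $10101$. The group $\Sym_5$ acts
trivially, so the lowest weight is $D^{(5)}$. For $p=3$ and $c=1$ they are $01201$
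and its two translates. The group acts by the sign character, which is $D^{(3,2)}$
in characteristic $3$.

\end{document}
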